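\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\He}{\operatorname{He}}

\begin{document}

\title[Betti numbers in large dimension]{Betti numbers of random real hypersurfaces in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the expected Betti numbers of a random real algebraic hypersurface depend on the dimension $n$ of the ambient manifold. We show that the upper bound of Gayet and Welschinger on the $k$-th Betti number is sharp up to a factor $n^{O(1)}e^{O(|k-n/2|)}$. The earlier lower bounds were doubly exponentially small in $n$. For a Kostlan hypersurface of any degree $d\geq3$, the expected total Betti number is $(d-1)^{n/2}$ up to a power of $n$. This includes even $n$, where the Euler characteristic vanishes. We also obtain the exponential growth rate of the mean Betti numbers of sublevel sets of pure spherical spin glasses between the two threshold energies.
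\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective manifold of dimension $n\geq 2$ defined over $\R$. Let $L\to X$ be a real holomorphic line bundle, with a real Hermitian metric whose first Chern form $\omega$ is positive. Volumes in the real locus $\R X$ are measured with the K\"ahler metric $\omega(\cdot,J\cdot)$. The $L^2$ scalar product defines a Gaussian measure on the real sections of $L^d$, and we write $Z_d\subset\R X$ for the zero set of a random section. In the basic example $\R X=\R P^n$, this section is the \emph{Kostlan polynomial}, that is, the centered Gaussian homogeneous polynomial $P$ on $\R^{n+1}$ with
$$\E\,P(x)P(y)=\langle x,y\rangle^d.$$
We are interested in the Betti numbers $b_k(Z_d)$, with coefficients in $\mathbb Z/2$, and especially in their dependence on $n$.

The known upper bounds are expressed with random matrices. Let $G_m$ be a real symmetric $m\times m$ matrix with density proportional to $e^{-\tr G^2/4}$. Let $\ind$ denote the number of negative eigenvalues, and set
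$$I_j(m,k,u):=\E\left[|\det(G_m-u)|^j\,\mathbf 1_{\ind(G_m-u)=k}\right],\qquad j=0,1,2.$$
By counting the critical points of a Lefschetz pencil, Gayet and Welschinger \cite{GW16} proved that, for $0\le k\le n-1$,
\begin{equation}\label{e:GW}
\limsup_{d\to\infty}\frac{\E\, b_k(Z_d)}{d^{n/2}}\leq c_k^+(n)\Vol(\R X),\qquad c_k^+(n):=\frac{I_1(n-1,k,0)}{\sqrt{\pi}\,2^{(n-1)/2}}.
\end{equation}
The sum of the constants $c_k^+(n)$ is $n^{n/2}e^{O(n)}$, while $c_k^+(n)\le e^{-c_\alpha n^2}$ for large $n$ when $k\le \alpha n$ and $\alpha<1/2$. In \cite{GW14,GW15}, the same authors obtained lower bounds of order $d^{n/2}$. As in the barrier method of Nazarov and Sodin \cite{NS09}, they force a prescribed component to appear in a ball of radius comparable to $d^{-1/2}$. The resulting constants are of the form $\exp(-e^{Cn})$. To our knowledge this gap has remained open, even for $k=0$. We refer to \cite{We} for a survey, and to \cite{FLL,Ga,Wi} for other ensembles and for high levels.

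The alternating sum of the Betti numbers is much better understood. Its mean was computed by Podkorytov \cite{Po}, B\"urgisser \cite{Bu} and Letendre \cite{Le}. For random sums of Laplace eigenfunctions, Dang and Rivi\`ere \cite{DR} derived it from the mean of the whole conormal cycle. They write this current as the pull-back of a Dirac mass, push the Gaussian measure forward to a space of jets, and average the Jacobian as a Berezin integral. In the algebraic setting the outcome is a multiple of $\E\det G_{n-1}$. For odd $n$, this bounds the total Betti number from below within a power of $n$ of \eqref{e:GW}, but it gives no lower bound on a prescribed $b_k$. For even $n$, it is zero.

A related question appears in statistical physics, where $d$ is fixed and $n\to\infty$. The restriction of $P$ to the unit sphere is then the pure spherical $d$-spin Hamiltonian. Auffinger, Ben Arous and \v Cern\'y \cite{ABC} counted its critical points. Auffinger and Ben Arous \cite{AB} found that the mean Euler characteristic of its sublevel sets is exponentially large and changes sign rapidly with the energy. Because of these cancellations, their formulas do not determine the individual Betti numbers.

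In this article we apply the Kac--Rice formula to another quantity, whose Jacobian weight is a \emph{square} and which bounds each Betti number from below.

\section{Statement of the main results}

Throughout, $c$ and $C$ are positive absolute constants which may change from line to line. Any dependence on a parameter is indicated.

\begin{theo}\label{t:main}
For every $n\geq2$, every $0\leq k\leq n-1$ and every $(X,L)$ as above,
$$\liminf_{d\to\infty}\frac{\E\, b_k(Z_d)}{d^{n/2}}\geq n^{-C}e^{-C\left|k-\frac{n-1}{2}\right|}\,c_k^+(n)\Vol(\R X).$$
\end{theo}

Thus \eqref{e:GW} is sharp up to a power of $n$ when $|k-n/2|=O(\log n)$, and up to $e^{O(n)}$ for all $k$. In projective space the answer takes a simple form.

\begin{coro}\label{c:kostlan}
For Kostlan hypersurfaces of $\R P^n$, the lower and upper limits of $d^{-n/2}\,\E\, b_k(Z_d)$ as $d\to\infty$ are both equal to
$$e^{O(n)}\,\PP(\ind G_{n-1}=k),$$
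uniformly in $k$. For the number of connected components, they are $3^{-n^2/4+o(n^2)}$.
\end{coro}

Our second theorem involves no limit. We write $b_*$ for the sum of the Betti numbers.

\begin{theo}\label{t:sqrt}
For all $n\geq2$ and $d\geq3$, the Kostlan hypersurface $Z_d\subset\R P^n$ satisfies
$$c\,n^{-27}(d-1)^{n/2}\leq\E\, b_*(Z_d)\leq Cn^2(d-1)^{n/2}.$$
\end{theo}

The total Betti number of the complex hypersurface is of order $(d-1)^n$. So this is a square root law which is uniform in the degree and holds whatever the parity of $n$.

\subsection{Outline of the proof}

The number of critical points of a function $f$ with a given local property is the integral of
\begin{equation}\label{e:dirac}
(\nabla f)^*\delta_0\;|\det\nabla^2f|
\end{equation}
against the indicator of that property. Removing the absolute value gives an Euler characteristic, and keeping it gives a Morse upper bound.

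We count instead the critical points which lie just below the level, have one very small positive Hessian eigenvalue, and have a third derivative of order one in the corresponding direction. Such a point belongs to a birth--death pair in the sense of Cerf \cite{Ce}, and the level passes between the two critical values. Near the pair, there are two linked spheres, one on each side of the level set. They produce a homology class that cannot be killed by the rest of the hypersurface. The whole picture fits in a ball of radius $n^{-O(1)}$, where Taylor's formula is enough, so we never have to control $f$ on a ball of unit size.

When we average \eqref{e:dirac} over these points, the repulsion between the small eigenvalue and the other ones contributes a second determinant. The result is $I_2(n-1,k,u)$, up to a power of $n$ and an explicit factor. Its sum over $k$ is the mean of a polynomial, namely the Berezin integral behind \cite{DR} with two families of odd variables in place of one. To treat each $k$ separately, we compare $I_2$ with $I_1$, using the log-concavity of the distribution function of the index.

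\subsection{Application: spherical spin glasses}

Let $M_\ell:=\{x\in\Sp^n:P(x)\leq\ell\}$, and let $\tilde b_k$ denote reduced Betti numbers. We set
$$\theta:=\sqrt{1-1/d},\qquad u:=\ell/\theta,\qquad S(\ell):=(d-1)^{n/2}\exp\left(-\frac{(d-2)\ell^2}{4(d-1)}\right),$$
and we write $\mathsf s$ for the distribution function of the semicircle law on $[-2,2]$.

\begin{theo}\label{t:spin}
Let $n\geq2$, $d\geq3$, $0<\varepsilon<1$ and $|u|\leq(2-\varepsilon)\sqrt n$. For $0\leq k\leq n-1$, set $t:=|k-n\,\mathsf s(u/\sqrt n)|$. Then
$$n^{-C_\varepsilon}e^{-C_\varepsilon t^2}S(\ell)\leq\E\,\tilde b_k(M_\ell)\leq\sum_{j=0}^{n-1}\E\,\tilde b_j(M_\ell)\leq3(n+1)S(\ell).$$
\end{theo}

\begin{coro}\label{c:spin}
Fix $d\geq3$ and $|E|<2\theta$. Let $\ell=E\sqrt n$ and $n\to\infty$. If $k=n\,\mathsf s(E/\theta)+o(\sqrt n)$, then
$$\frac1n\log\E\,\tilde b_k(M_\ell)\longrightarrow\frac12\log(d-1)-\frac{(d-2)E^2}{4(d-1)}.$$
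If $k\le n-1$ and $|k/n-\mathsf s(E/\theta)|\geq\eta>0$, then $\PP(\tilde b_k(M_\ell)\neq0)\leq e^{-c'n^2}$ for large $n$, where $c'>0$ depends on $d,E,\eta$.
\end{coro}

The limit is the complexity of critical points found in \cite{ABC}. At every such energy, including those where the mean Euler characteristic vanishes, the homology is therefore as large on the exponential scale as Morse theory allows.

\subsection{Further questions}
\begin{itemize}
\item Our powers of $n$ are not optimal. For $k$ far from $n/2$, we do not decide whether \eqref{e:GW} overestimates $\E\,b_k$ by an exponential factor.
\item The lower bounds concern expectations. Estimates holding with high probability for fixed $d$ would require a further argument.
\item For the sums of eigenfunctions of \cite{DR}, the Hessian on the nodal set is nearly traceless. We do not treat that ensemble.
\end{itemize}

\subsection{Organization of the article}
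Section~\ref{s:prel} contains the topological lemma, the law of the jets and some facts on matrices of given index. The theorems are proved in Section~\ref{s:proof}. The Berezin integral used there is evaluated in Section~\ref{s:berezin}.

\section{Preliminary results}\label{s:prel}

\subsection{Cusps and homology}

Let $0<\delta\leq1\leq M$ and $a:=c_0\delta/M^2$. Here $c_0$ is a small absolute constant, fixed in the proof of Lemma~\ref{l:cusp}.

\begin{defi}\label{d:cusp}
Let $0\leq k\leq n-1$. A function $F$ of class $\mathcal C^4$ near the ball $\{|v|\leq10a\}\subset\R^n$ is a \emph{$k$-cusp at level $\ell$} if the following hold.
\begin{enumerate}
\item $\nabla F(0)=0$ and $0.4\,a^3<\ell-F(0)<0.6\,a^3$.
\item $A:=D^2F(0)$ has a unit eigenvector $e$ whose eigenvalue $\mu$ satisfies $|\mu-6a|<a/100$. On $e^\perp$, the index of $A$ is $k$ and all its eigenvalues have modulus greater than $\delta$.
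\item For one of the two choices of $e$, the number $\tau:=D^3F(0)[e,e,e]$ satisfies $|\tau+12|<1/100$.
\item On the closed ball, the multilinear forms $D^3F$ and $D^4F$ have norm less than $M$.
\end{enumerate}
\end{defi}

\begin{lemm}\label{l:cusp}
Let $F$ be a $k$-cusp at level $\ell$.
\begin{itemize}
\item[(a)] The ball $\{|v|<3a\}$ contains discs $D_-$ and $D_+$, of dimensions $k+1$ and $n-k$, such that $F<\ell$ on $\partial D_-$ and $F>\ell$ on $\partial D_+$. Moreover $D_-$ meets $\partial D_+$ at exactly one point, transversally.
\item[(b)] If $\nabla F(v)=0$ and $0<|v|\leq10a$, then $F(v)>\ell$.
\end{itemize}
\end{lemm}

\begin{proof}
Write $v=ye+z$ with $z\perp e$. For $|y|\leq2a$ and $|z|\leq a$, Taylor's formula shows that $F(v)-F(0)$ differs from $\frac\mu2y^2+\frac\tau6y^3+\frac12\langle Az,z\rangle$ by at most
$$2Ma^2|z|+\tfrac76Ma|z|^2+2Ma^4\leq\left(\tfrac\delta8+\tfrac76Ma\right)|z|^2+\tfrac{8M^2a^4}{\delta}+2Ma^4.$$
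Set $p(y):=3ay^2-2y^3$. If $c_0$ is small, we obtain on this box
\begin{equation}\label{e:normal}
\left|F(v)-F(0)-p(y)-\tfrac12\langle Az,z\rangle\right|\leq\tfrac\delta4|z|^2+\tfrac1{20}a^3.
\end{equation}

Let $V_-,V_+\subset e^\perp$ be the negative and positive spaces of $A|_{e^\perp}$, and define
$$D_-:=\{0\leq y\leq2a,\ z\in V_-,\ |z|\leq a\},\qquad D_+:=\{|y|\leq a,\ z\in V_+,\ |z|\leq a\}.$$
We have $\delta a^2/4\geq a^3$. On $[0,2a]$ we have $p\leq a^3$, with $p\leq0$ at both ends. Hence $F-F(0)\leq a^3/20$ on $\partial D_-$. On $[-a,a]$ we have $p\geq0$, with $p\geq a^3$ at both ends. Hence $F-F(0)\geq19a^3/20$ on $\partial D_+$. Finally $D_-\cap\partial D_+=\{ae\}$, and the tangent spaces at this point are $\R e\oplus V_-$ and $V_+$. This proves (a).

Let $v$ be as in (b). Since $|\nabla F(v)-Av|\leq M|v|^2/2$, we get
\begin{equation}\label{e:z}
\delta|z|\leq|Az|\leq M|v|^2/2.
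\end{equation}
Therefore $M|z|\leq5c_0|v|$ and $|v|\leq2|y|$. The component of $\nabla F(v)=0$ along $e$ gives
$$|\mu y+\tfrac\tau2y^2|\leq M|y||z|+\tfrac M2|z|^2+\tfrac M6|v|^3\leq Cc_0y^2.$$
As $y\neq0$, this forces $|y-a|\leq a/100$ for small $c_0$. So $v$ lies in the box and $p(y)\geq0.99a^3$. By \eqref{e:z}, both $|\langle Az,z\rangle|$ and $\delta|z|^2$ are at most $Cc_0a^3$. Now \eqref{e:normal} gives $F(v)-F(0)>0.6a^3$.
\end{proof}

\begin{lemm}\label{l:link}
Let $Y$ be a closed subset of a closed $n$-manifold $W$. Suppose that $W$ contains $N$ disjoint coordinate balls $\{|v|<3a\}$. Suppose that each of them carries a $k$-cusp $F$ at level $\ell$, having $\ell$ as a regular value, with $\{F=\ell\}\subset Y\subset\{F\leq\ell\}$ in that ball. Then $\tilde b_k(Y)\geq N$.
\end{lemm}

\begin{proof}
Let $D^i_\pm$ be the discs in the $i$-th ball. After a small generic translation, $D^i_-$ is transverse to $\{F=\ell\}$ and Lemma~\ref{l:cusp}(a) still holds. Then $R_i:=D_-^i\cap\{F\geq\ell\}$ is a compact $(k+1)$-manifold with boundary in $Y$. It meets $\partial D^i_+$ once, transversally. It does not meet $\partial D_+^j$ for $j\neq i$, and $Y$ meets none of the spheres $\partial D^j_+$.

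Assume that $\sum\epsilon_i\partial R_i=\partial\Gamma$ for a chain $\Gamma$ in $Y$, with $\epsilon_i\in\mathbb Z/2$. The cycle $\Gamma+\sum\epsilon_iR_i$ of $W$ has intersection number $\epsilon_j$ with $\partial D^j_+$. This number vanishes because $\partial D^j_+$ is a boundary. The classes $[\partial R_i]$ are thus independent in $\tilde H_k(Y)$.
\end{proof}

\subsection{The law of the jets}\label{ss:jets}

For $3\le d<\infty$, let $W_d$ be the sphere of radius $\sqrt d$ in $\R^{n+1}$, and let $f(x):=P(x/\sqrt d)$ on $W_d$. At $x\in W_d$ we use the chart $v\in x^\perp\mapsto\sqrt d\,(x+v)/|x+v|$, in which $f$ becomes a function $F_x$. For $d=\infty$, let $f$ be the Bargmann--Fock field on $W_\infty=\R^n$, with covariance $e^{-|x-y|^2/2}$. In this case we set $F_x:=f(x+\cdot)$ and $\theta=1$.

In both cases the law of $F_x$ does not depend on $x$. Expanding the covariance gives
$$F_x(v)=w_d(v)\sum_{j\geq0}Q_j(v),\qquad w_d(v):=(1+|v|^2/d)^{-d/2}.$$
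The $Q_j$ are independent homogeneous Gaussian polynomials with
$$\E\, Q_j(v)Q_j(v')=\binom djd^{-j}\langle v,v'\rangle^j.$$
For $d=\infty$, one reads $w_d=e^{-|v|^2/2}$ and $\binom djd^{-j}=1/j!$. In particular $F_x(0)=Q_0$ and $\nabla F_x(0)=\nabla Q_1$ are standard Gaussian, and
\begin{equation}\label{e:hess}
D^2F_x(0)=\theta G_n-Q_0,
\end{equation}
where $G_n$ depends only on $Q_2$. When $Q_1=0$, the cubic part of $F_x$ is $Q_3$.

We call $x$ a $k$-cusp of $f$ if $F_x$ is a $k$-cusp. By Lemma~\ref{l:cusp}(b), two $k$-cusps at the same level are at distance at least $9a$ from each other. Their coordinate balls $\{|v|<3a\}$ are therefore disjoint.

\subsection{Matrices with a given index}

The eigenvalues of $G_n$ have density proportional to $\prod_{i<l}|x_i-x_l|\prod_ie^{-x_i^2/4}$, and the normalization is Mehta's integral \cite{Me}. Set
$$\kappa_n:=\frac{1}{2^{(n+1)/2}\Gamma(n/2)}.$$
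Singling out one eigenvalue gives, for every measurable $h\geq0$,
\begin{equation}\label{e:single}
\E\sum_{i=1}^nh\big(x_i;\{x_l\}_{l\neq i}\big)=\kappa_n\int_\R e^{-x^2/4}\,\E\big[|\det(G_{n-1}-x)|\,h(x;\operatorname{spec}G_{n-1})\big]dx.
\end{equation}
As observed in \cite{Fy,ABC}, the $(k+1)$-th smallest eigenvalue of $G_n$ thus has density
\begin{equation}\label{e:density}
p_{n,k+1}(u)=\kappa_ne^{-u^2/4}I_1(n-1,k,u).
\end{equation}
We will also use the elementary relations
\begin{equation}\label{e:kappa}
\frac{\Vol(\Sp^n)}{(2\pi)^{n/2}}=4\sqrt\pi\,\kappa_{n+1},\qquad\kappa_n\kappa_{n+1}=\frac{1}{2^{5/2}\sqrt\pi\,(n-1)!},\qquad\kappa_n\leq\sqrt n\,\kappa_{n+1}.
\end{equation}

Let $\E_j$ be the expectation for the law of $G_m-u$ weighted by $|\det|^j\mathbf 1_{\ind=k}$ and normalized. We write $\lambda_1<\dots<\lambda_m$ for the eigenvalues of $G_m-u$. The next lemma is a loop equation in the sense of \cite{Jo}, written with vector fields that preserve the index.

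\begin{lemm}\label{l:virial}
Let $m\geq1$, $0\leq k\leq m$ and $|u|\leq3\sqrt m$. Then
$$\E_j\sum_i\lambda_i^2\leq Cm^2\quad(j=0,1,2),\qquad\E_2\sum_i|\lambda_i|^{-1}\leq Cm^{3/2},$$
and
\begin{equation}\label{e:I1I0}
e^{-Cm}m^{m/2}\leq\frac{I_1(m,k,u)}{I_0(m,k,u)}\leq e^{Cm}m^{m/2}.
\end{equation}
\end{lemm}

\begin{proof}
The weighted law is supported on the sector $\lambda_1<\dots<\lambda_k<0<\lambda_{k+1}<\dots<\lambda_m$. Its density $\rho$ is proportional to
$$\prod_i|\lambda_i|^je^{-(\lambda_i+u)^2/4}\prod_{i<l}(\lambda_l-\lambda_i).$$
Let $V_i:=\operatorname{sign}(\lambda_i)|\lambda_i|^\gamma$, with $0\leq\gamma\leq1$ and $j+\gamma>0$. The field $\rho V$ has no flux through the boundary of the sector, so
\begin{equation}\label{e:loop}
(j+\gamma)\,\E_j\sum_i|\lambda_i|^{\gamma-1}+\E_j\sum_{i<l}\frac{V_l-V_i}{\lambda_l-\lambda_i}=\frac12\E_j\sum_iV_i(\lambda_i+u).
\end{equation}
All the terms on the left are nonnegative. For $\gamma=1$, the left side is at most $Cm^2$, and $\lambda(\lambda+u)\geq(\lambda^2-u^2)/2$. This gives the first bound. By H\"older's inequality, the right side of \eqref{e:loop} is then at most $Cm^{(3+\gamma)/2}$. Taking $(j,\gamma)=(2,0)$ gives the second bound.

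Taking $(j,\gamma)=(0,1/2)$ gives
$$\E_0\sum_{i,l}\left(|\lambda_i|^{1/2}+|\lambda_l|^{1/2}\right)^{-1}\leq Cm^{7/4}.$$
If $N(x):=\#\{i:|\lambda_i|\leq x\}$, it follows that $\E_0N(x)^2\leq Cm^{7/4}\sqrt x$. Therefore
$$\E_0\sum_i\log_+\frac{\sqrt m}{|\lambda_i|}=\int_0^{\sqrt m}\E_0N(x)\frac{dx}x\leq Cm.$$
Since $I_1/I_0=\E_0\prod|\lambda_i|$, Jensen's inequality gives the lower bound in \eqref{e:I1I0}. The upper bound follows from
$$\frac{I_0}{I_1}=\E_1\prod_i|\lambda_i|^{-1}\geq\Big(\frac1m\E_1\sum_i\lambda_i^2\Big)^{-m/2},$$
which is again Jensen's inequality.
\end{proof}

\section{Proof of Theorems~\ref{t:main}, \ref{t:sqrt} and~\ref{t:spin}}\label{s:proof}

\subsection{The mean number of cusps}

All our lower bounds come from the following estimate.

\begin{prop}\label{p:intensity}
For every $n\geq2$, one can choose $\delta$ and $M$, with $a\le cn^{-11/2}$, so that the following holds. Let $3\leq d\leq\infty$, $0\leq k\leq n-1$ and $|u|\leq2\sqrt n$. Then the mean number $\iota_k$ of $k$-cusps of $f$ at level $\ell=\theta u$, per unit volume of $W_d$, satisfies
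$$\iota_k\geq c\,n^{-28}\,(2\pi)^{-n/2}\theta^n\kappa_n\,e^{-\ell^2/2-u^2/4}\,I_2(n-1,k,u).$$
\end{prop}

\begin{proof}
Apart from $\nabla F(0)=0$, the conditions of Definition~\ref{d:cusp} are open. We average \eqref{e:dirac} with the weighted Kac--Rice formula \cite[Th.~6.4]{AW}, which extends to indicators of open conditions by monotone convergence. This gives
\begin{equation}\label{e:KR}
\iota_k=(2\pi)^{-n/2}\,\E\big[|\det D^2F(0)|\,\mathbf 1_{F\text{ is a }k\text{-cusp}}\,\big|\,Q_1=0\big].
\end{equation}

\emph{Choice of the parameters.} Let $\Omega$ be the set of spectra $\{\lambda_1,\dots,\lambda_{n-1}\}$ with exactly $k$ negative entries such that
$$\sum\lambda_i^2\leq Kn^2,\qquad\sum|\lambda_i|^{-1}\leq Kn^{3/2}.$$
By Lemma~\ref{l:virial} and Markov's inequality, we can fix an absolute constant $K\geq1$ such that
\begin{equation}\label{e:half}
\E\big[\det(G_{n-1}-u)^2\,\mathbf 1_{\operatorname{spec}(G_{n-1}-u)\in\Omega}\big]\geq\tfrac12I_2(n-1,k,u).
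\end{equation}
We take $\delta:=1/(2Kn^{3/2})$ and $M:=C_1n^2$, with $C_1$ a large absolute constant. Then $a$ is a small constant times $n^{-11/2}$.

We restrict \eqref{e:KR} to the following event. First, $Q_0=\theta u'$ satisfies condition (1). Second, the spectrum of $G_n-u'$ consists of a number $\nu$ with $|\theta\nu-6a|<a/100$, together with an element of $\Omega$. By \eqref{e:hess} and $\theta>1/2$, condition (2) then holds.

\emph{Higher derivatives.} Fix $Q_0$ and $Q_2$ in this event, and a choice of $e$. The variable $\tau=6Q_3(e)$ is a centered Gaussian with variance between $4/3$ and $6$. So condition (3) holds with probability at least an absolute constant $c_2>0$.

The symmetric tensor defining $Q_j$ has mean square Hilbert--Schmidt norm at most $n^j/j!$. Consider the derivatives of order at most $4$ of $\sum_{j\geq3}Q_j$ on $\{|v|\leq1/n\}$. The mean of the supremum of their norms is at most
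$$C\sum_{j\geq3}\frac{j^4\,n^{j/2-(j-4)_+}}{\sqrt{j!}}\leq Cn^2.$$
On the same ball, the derivatives of order at most $4$ are bounded by $Cn$ for $Q_0+Q_2$, and by $C$ for $w_d$. Since $10a\leq1/n$, condition (4) fails with probability at most $c_2/2$ if $C_1$ is large. Thus $F$ is a $k$-cusp with conditional probability at least $c_2/2$.

\emph{The second determinant.} It remains to integrate over $Q_0$ and $G_n$. By \eqref{e:single}, the integrand in the variables $(\nu,\lambda_1,\dots,\lambda_{n-1})$ is
$$\theta^n\nu\prod_i|\lambda_i|\;\times\;\kappa_ne^{-(\nu+u')^2/4}\prod_i|\lambda_i-\nu|\;\times\;\big(\text{density of }\operatorname{spec}(G_{n-1}-u')\big).$$
On $\Omega$ we have $\nu\sum|\lambda_i|^{-1}\leq1/2$, hence $\prod|\lambda_i-\nu|\geq\frac12\prod|\lambda_i|$.

Moreover $|u'-u|\leq a^3$, $|u|\leq2\sqrt n$ and $|\sum\lambda_i|\leq Cn^{3/2}$. Replacing $u'$ by $u$, and $e^{-(\nu+u')^2/4}$ by $e^{-u^2/4}$, therefore changes the integrand by a bounded factor. The integral of $\nu\,d\nu$ is at least $ca^2$, and condition (1) has probability at least $ca^3e^{-\ell^2/2}$. We conclude with \eqref{e:half} and $a^5\geq cn^{-28}$.
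\end{proof}

Let now $d<\infty$. Almost surely, $\ell$ is a regular value of $f$. We multiply $\iota_k$ by $\Vol(W_d)=d^{n/2}\Vol(\Sp^n)$ and use Lemma~\ref{l:link} and \eqref{e:kappa}. For $|u|\le2\sqrt n$, this gives
\begin{equation}\label{e:master}
\E\,\tilde b_k(M_\ell)\geq c\,n^{-28}(d-1)^{n/2}e^{-\ell^2/2-u^2/4}\,\frac{I_2(n-1,k,u)}{(n-1)!}.
\end{equation}
For $\ell=0$, \emph{the same bound holds for $\E\,\tilde b_k(Z_d)$ in $\R P^n$.} Indeed, keep only the cusps lying in a fixed hemisphere of $W_d$, at distance more than $3a$ from its boundary. This region has at least a third of the total volume, and the corresponding balls have disjoint images in $\R P^n$.

\subsection{Two estimates on eigenvalues}

\begin{lemm}\label{l:density}
Let $|u|\leq(2-\varepsilon)\sqrt n$, $0\le k\le n-1$ and $t:=|k-n\,\mathsf s(u/\sqrt n)|$. Then
$$p_{n,k+1}(u)\geq n^{-C_\varepsilon}e^{-C_\varepsilon t^2}.$$
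\end{lemm}

\begin{proof}
Let $x_1<\dots<x_n$ be the eigenvalues of $G_n$. We claim that
$$\PP\left(\sqrt n\,|x_{k+1}-u|\leq C_\varepsilon(t+\sqrt{\log n})\right)\geq3/4.$$
O'Rourke \cite{OR} proved that, whenever $j/n$ converges in $(0,1)$, the variable
$$\sqrt{n/\log n}\,\big(x_j-\sqrt n\,\mathsf s^{-1}(j/n)\big)$$
converges in law to a centered Gaussian. These variables are therefore tight when $j/n$ stays in a compact subset of $(0,1)$. This proves the claim if $(k+1)/n$ belongs to $\mathsf s([-2+\varepsilon/2,2-\varepsilon/2])$, where $\mathsf s^{-1}$ is Lipschitz. Otherwise $t+1\geq c_\varepsilon n$, and the claim follows from $\E\|G_n\|\leq C\sqrt n$.

The variable $\xi:=\tr G_n/n$ is Gaussian with variance $2/n$, and it is independent of $x^0:=x_{k+1}-\xi$. After enlarging $C_\varepsilon$, the claim holds for $x^0$ with probability at least $1/2$. The lemma follows from
$$p_{n,k+1}(u)=\sqrt{n/4\pi}\;\E\, e^{-n(u-x^0)^2/4}.\qedhere$$
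\end{proof}

\begin{prop}\label{p:ratio}
For $0\leq k\leq n-1$, one has
$$\kappa_nI_1(n-1,k,0)\geq n^{-C}e^{-C\left|k-\frac{n-1}2\right|}\,I_0(n-1,k,0).$$
\end{prop}

\begin{proof}
By the symmetry $G\mapsto-G$, we may assume that $t:=\frac{n-1}2-k\geq0$. If $t>(n-1)/4$, the result follows from \eqref{e:I1I0} and Stirling's formula. We suppose from now on that $t\leq(n-1)/4$, and we set
$$q_j:=\PP(\ind G_n\leq j).$$

\emph{Step 1: reduction to $q_k/q_{k+1}$.} We have $q_k=\PP(x_{k+1}>0)$, and $q_k\leq1/2$ by symmetry. The eigenvalue $x_{k+1}$ is $1$-Lipschitz for the Hilbert--Schmidt norm. With $\Phi$ the standard normal distribution function, Gaussian isoperimetry gives
$$\PP(x_{k+1}>-h)\geq\Phi\big(\Phi^{-1}(q_k)+h/\sqrt2\big),\qquad h>0.$$
Differentiating at $h=0$, we get $p_{n,k+1}(0)\geq cq_k$. On the other hand, $G_{n-1}$ has the law of a principal minor of $G_n$. By interlacing, $I_0(n-1,k,0)\leq q_{k+1}$. In view of \eqref{e:density}, it suffices to show that $q_{k+1}/q_k\leq n^Ce^{Ct}$.

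\emph{Step 2: the sequence $(q_j)$ is log-concave.} We use the four functions theorem \cite{AD,KR}. It concerns a finite product of totally ordered $\sigma$-finite measure spaces. If nonnegative functions on this product satisfy $f_1(\mathbf x)f_2(\mathbf y)\leq f_3(\mathbf x\wedge \mathbf y)f_4(\mathbf x\vee \mathbf y)$ for all $\mathbf x,\mathbf y$, then $\int f_1\int f_2\leq\int f_3\int f_4$.

We apply it on $[-\infty,\infty]^{n+1}$, where each factor carries Lebesgue measure plus unit masses at $\pm\infty$. Let $h_j$ be the density on $\R^n$ of the ordered eigenvalues of $G_n$, multiplied by $\mathbf 1_{\ind\leq j}$. For $x,y\in\R^n$, define
\begin{align*}
f_1(x,+\infty)&=h_{j+1}(x),&f_2(-\infty,y)&=h_{j-1}(y),\\
f_3(-\infty,y)&=h_j(y),&f_4(x,+\infty)&=h_j(x),
\end{align*}
and let these functions vanish elsewhere.

Suppose that $f_1(\mathbf x)f_2(\mathbf y)>0$. Both vectors are increasing. Counting $-\infty$, they have at most $j+1$ and $j$ negative entries respectively. So the finite parts of $\mathbf x\wedge\mathbf y$ and $\mathbf x\vee\mathbf y$ each have at most $j$ negative entries. The Gaussian factors on the two sides agree, since the entries are only permuted.

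For the Vandermonde factors, replace $\pm\infty$ by $\pm R$ with $R$ large. For $i<l$, one has
$$(\mathbf x_l-\mathbf x_i)(\mathbf y_l-\mathbf y_i)\leq(\mathbf x_l\wedge\mathbf y_l-\mathbf x_i\wedge\mathbf y_i)(\mathbf x_l\vee\mathbf y_l-\mathbf x_i\vee\mathbf y_i).$$
Indeed, the difference is $|\mathbf x_i-\mathbf y_i||\mathbf x_l-\mathbf y_l|$ if $\mathbf x_i-\mathbf y_i$ and $\mathbf x_l-\mathbf y_l$ have opposite signs, and it is zero otherwise. We multiply over $i<l$, divide by $R^{2n}$ and let $R\to\infty$. This verifies the hypothesis of the theorem, and so $q_{j+1}q_{j-1}\leq q_j^2$.

\emph{Step 3: conclusion.} Integrating Lemma~\ref{l:density} over $u\in[0,n^{-1/2}]$ gives
$$q_j\geq n^{-C}e^{-C(j-n/2)^2}.$$
Let $r:=\lfloor t\rfloor+1$, so that $k+1-r\geq k-t\geq0$. By Step 2,
$$\log\frac{q_{k+1}}{q_k}\leq\frac1r\log\frac{q_{k+1}}{q_{k+1-r}}\leq\frac{C\log n+C(2t+1)^2}r\leq C\log n+Ct.\qedhere$$
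\end{proof}

\subsection{The limit of large degree}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\iota_k$ be the intensity of Proposition~\ref{p:intensity} for $d=\infty$ and $\ell=0$, and fix $T>2$. For $g\in\mathcal C^4([0,T]^n)$, let $N_T(g)$ be the number of $x\in(1,T-1)^n$ such that $g(x+\cdot)$ is a $k$-cusp at level $0$. Cusps are nondegenerate critical points subject to open conditions, so $N_T$ is lower semicontinuous. Its mean for the Bargmann--Fock field is $(T-2)^n\iota_k$.

Around $x\in\R X$, use the chart $v\mapsto\exp_x(v/\sqrt{\pi d})$ and trivialize the real line bundle by radial parallel transport. After multiplication by a constant, the covariance of the random section converges to $e^{-|v-v'|^2/2}$. The convergence holds in $\mathcal C^\infty$ on compact sets, uniformly in $x$. This is the near-diagonal expansion of the Bergman kernel \cite[Ch.~4]{MM}; see \cite{Le} for the real locus. The rescaled section thus converges in law in $\mathcal C^4([0,T]^n)$, and the mean of its $N_T$ is at least $(T-2)^n\iota_k-o(1)$, uniformly in $x$.

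The manifold $\R X$ contains $(1-o(1))(\pi d)^{n/2}T^{-n}\Vol(\R X)$ disjoint images of $[0,T]^n$ under such charts. For large $d$, the section almost surely vanishes transversally. By Lemmas~\ref{l:cusp}(b) and~\ref{l:link}, $b_k(Z_d)$ is at least the sum of the corresponding numbers $N_T$. Letting $d\to\infty$ and then $T\to\infty$, we obtain
$$\liminf_{d\to\infty}d^{-n/2}\,\E\,b_k(Z_d)\geq\pi^{n/2}\iota_k\Vol(\R X).$$

Write $I_j:=I_j(n-1,k,0)$. Proposition~\ref{p:intensity} and the Cauchy--Schwarz inequality $I_2\geq I_1^2/I_0$ give
$$\pi^{n/2}\iota_k\geq c\,n^{-28}2^{-n/2}\kappa_nI_2\geq c\,n^{-28}\,\frac{\kappa_nI_1}{I_0}\,c_k^+(n).$$
Proposition~\ref{p:ratio} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:kostlan}]
With our normalization,
$$\Vol(\R P^n)=\sqrt\pi/\Gamma\big(\tfrac{n+1}2\big)=n^{-n/2}e^{O(n)}.$$
The first assertion follows from \eqref{e:GW}, Theorem~\ref{t:main} and \eqref{e:I1I0}. The second follows from the known asymptotics $\PP(G_m>0)=3^{-m^2/4+o(m^2)}$; see \cite{DM,BoG}.
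\end{proof}

\subsection{Arbitrary degree}

Let $\Crit_k(J)$ be the number of critical points of $P|_{\Sp^n}$ with index $k$ and value in $J$. The Kac--Rice formula, together with \eqref{e:hess}, \eqref{e:density} and \eqref{e:kappa}, gives the identity of \cite{ABC}:
\begin{equation}\label{e:crit}
\E\Crit_k(J)=2\sqrt2\int_JS(\ell')\,p_{n+1,k+1}(\ell'/\theta)\,d\ell'\leq3\,\sup_JS\cdot\PP(\theta x_{k+1}\in J).
\end{equation}
Here $x_{k+1}$ is the $(k+1)$-th smallest eigenvalue of $G_{n+1}$. The function $P|_{\Sp^n}$ is almost surely Morse. Morse theory for $M_\ell$ and for the pair $(\Sp^n,M_\ell)$ gives, for $0\leq k\leq n-1$,
\begin{equation}\label{e:morse}
\tilde b_k(M_\ell)\leq\min\big\{\Crit_k((-\infty,\ell]),\ \Crit_{k+1}((\ell,\infty))\big\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:sqrt}]
We sum the projective version of \eqref{e:master} over $k$, at $\ell=0$. This gives
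$$\E\,b_*(Z_d)\geq c\,n^{-28}(d-1)^{n/2}\,\frac{\E\det(G_{n-1})^2}{(n-1)!}.$$
Lemma~\ref{l:berezin} below shows that $\E\det(G_{n-1})^2\geq n!$, which proves the lower bound.

For the upper bound, let $\tilde Z\subset\Sp^n$ be the double cover of $Z_d$. We apply the Mayer--Vietoris sequence and the Morse inequalities to $\{P\leq0\}$ and $\{P\geq0\}$. They give $b_*(\tilde Z)\leq1+\sum_k\Crit_k(\R)$. By \eqref{e:crit}, the mean of the right side is at most $Cn(d-1)^{n/2}$. The Gysin sequence of the double cover gives $b_k(Z_d)\leq b_k(\tilde Z)+b_{k-1}(Z_d)$. Hence $b_*(Z_d)\leq n\,b_*(\tilde Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:spin} and Corollary~\ref{c:spin}]
By Cauchy--Schwarz and \eqref{e:density},
$$I_2(n-1,k,u)\geq I_1(n-1,k,u)^2=\kappa_n^{-2}e^{u^2/2}p_{n,k+1}(u)^2.$$
By \eqref{e:kappa}, $\kappa_n^2(n-1)!\leq\sqrt n$. Since $(d-1)^{n/2}e^{-\ell^2/2+u^2/4}=S(\ell)$, inequality \eqref{e:master} becomes
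$$\E\,\tilde b_k(M_\ell)\geq c\,n^{-29}S(\ell)\,p_{n,k+1}(u)^2.$$
Lemma~\ref{l:density} now gives the lower bound. For the upper bound, we use the first term of \eqref{e:morse} if $\ell\leq0$, and the second if $\ell>0$. In both cases $\sup_JS=S(\ell)$ in \eqref{e:crit}. This proves the theorem, and the first part of the corollary follows.

Finally, suppose that $k/n\geq\mathsf s(E/\theta)+\eta$. If $\theta x_{k+1}\leq\ell$, the empirical spectral measure of $G_{n+1}/\sqrt n$ lies in a fixed closed set which does not contain the semicircle law. By the large deviation principle of Ben Arous and Guionnet \cite{BG}, this has probability at most $e^{-c'n^2}$. Since $\sup S=e^{O(n)}$ for fixed $d$, we conclude by \eqref{e:crit}, \eqref{e:morse} and Markov's inequality. If $k/n\leq\mathsf s(E/\theta)-\eta$, we argue in the same way with the second term of \eqref{e:morse}.
\end{proof}

\section{The total weight via Berezin integration}\label{s:berezin}

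It remains to compute $\sum_kI_2(m,k,u)=\E\det(G_m-u)^2$. Such moments are classical; see \cite{BH}. We give the short derivation, which also shows why the parity of the dimension no longer matters. Let $\He_j(u):=\E(u+ig)^j$ be the Hermite polynomials, where $g$ is a standard Gaussian.

\begin{lemm}\label{l:berezin}
For all $m\geq1$ and $u\in\R$,
$$\E\det(G_m-u)^2=m!\sum_{j=0}^m(m-j+1)\frac{\He_j(u)^2}{j!}\geq(m+1)!.$$
\end{lemm}

\begin{proof}
Take anticommuting variables $\bar\psi_{\alpha s},\psi_{\alpha s}$, with $\alpha\in\{1,2\}$ and $1\leq s\leq m$. The Berezin integral extracts the coefficient of $\prod_{\alpha,s}\bar\psi_{\alpha s}\psi_{\alpha s}$. With this convention, $\det(G_m-u)^2$ is the integral of $\exp\sum_\alpha\bar\psi_\alpha\cdot(G_m-u)\psi_\alpha$.

Set $N_{\alpha\beta}:=\bar\psi_\alpha\cdot\psi_\beta$. Since $\E\,G_{st}G_{s't'}=\delta_{ss'}\delta_{tt'}+\delta_{st'}\delta_{ts'}$, the mean of the integrand is
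$$\exp\Big(-u(N_{11}+N_{22})-\tfrac12N_{11}^2-\tfrac12N_{22}^2-N_{12}N_{21}-(\bar\psi_1\cdot\bar\psi_2)(\psi_1\cdot\psi_2)\Big).$$
The terms $(\bar\psi_\alpha\cdot\bar\psi_\alpha)(\psi_\alpha\cdot\psi_\alpha)$ have vanished by anticommutation.

Let $g_1,g_2$ be standard real Gaussians and $w,w'$ standard complex Gaussians, all independent. The last display is the mean of
$$\exp\Big((ig_1-u)N_{11}+(ig_2-u)N_{22}+iwN_{12}+i\bar wN_{21}+iw'\,\bar\psi_1\cdot\bar\psi_2+i\bar w'\,\psi_1\cdot\psi_2\Big).$$
Its Berezin integral factorizes over $s$, and we find
$$\E\det(G_m-u)^2=\E\Big((ig_1-u)(ig_2-u)+|w|^2+|w'|^2\Big)^m.$$
We expand this by the binomial formula and use $\E(|w|^2+|w'|^2)^r=(r+1)!$. The inequality comes from the term $j=0$.
\end{proof}

With a single family of odd variables, the same computation gives $\E\det(G_m-u)=(-1)^m\He_m(u)$. For $m=n-1$ and $u=0$, this vanishes when $n$ is even, which is the parity phenomenon of \cite{DR}. With two families, one gets a sum of squares, and \eqref{e:master} turns it into a lower bound on the homology in every dimension.

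\end{document}
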